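\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ST}{\mathsf{T}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}

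\begin{document}
\title{On stability conditions and quantum cohomology of $\mathbb{P}^1$ orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Frobenius manifold given by the big quantum cohomology of an elliptic or Fano $\PP^1$ orbifold with three singular points is biholomorphic to the main component of the space of Bridgeland stability conditions on its derived category. The central charges are the oscillatory integrals of the mirror potential. The main tool is a maximum principle for masses and phases, which serves both to construct the map and to control it at the large radius limit.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Counting holomorphic spheres in a projective manifold deforms its cup product, and the deformed products fit together into a Frobenius manifold. By the work of Chen and Ruan \cite{CR}, the same holds for an orbifold once twisted sectors and orbi-spheres are included.

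Bridgeland \cite{B1} attached another complex manifold to the same geometry, namely the space of stability conditions on the derived category. No curves are counted in its definition. Mirror symmetry nevertheless suggests that in good cases the two manifolds coincide, and that central charges are solutions of the quantum differential equation. This expectation goes back to Bridgeland \cite{B3} and Takahashi \cite{T}; see also \cite{IOST}.

We study it for the orbifold projective lines $X=\PP^1_{a_1,a_2,a_3}$ with $a_i\ge2$ and
$$\chi:=\frac1{a_1}+\frac1{a_2}+\frac1{a_3}-1\ \ge\ 0.$$
For $\chi=0$ these are the \emph{elliptic} orbifolds $\PP^1_{3,3,3}$, $\PP^1_{2,4,4}$ and $\PP^1_{2,3,6}$. For $\chi>0$ they are \emph{Fano}, and are derived equivalent to the extended Dynkin quivers of types $D$ and $E$.

In the elliptic case, Hong and Shin \cite{HS} counted orbi-spheres directly and expressed small quantum products by theta series, which are functions on the upper half-plane $\HH$. The full potential is known from \cite{ST,KS,MR}. On the categorical side, $\HH$ parametrizes the slope stability conditions. Our purpose is to extend this coincidence to all directions of the big quantum cohomology, and globally.

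For $\PP^1$ the stability space was computed by Okada \cite{O}; see also \cite{Ma}. Bridgeland, Qiu and Sutherland \cite{BQS} treated the $A_2$ quiver, and Haiden, Katzarkov and Kontsevich \cite{HKK} treated the quivers of type $A$ and extended type $A$. This covers orbifold lines with at most two singular points. Their method uses flat surfaces, and relies on the mirror being one-dimensional. Qiu and Zhang \cite{QZ} studied the totally semistable locus for extended Dynkin quivers. Lifts of individual rays in quantum cohomology to paths of stability conditions are the subject of Halpern-Leistner's program \cite{HL,KRZ}.

Let $n=a_1+a_2+a_3-1$, and let $\Stab^\circ(X)$ be the component of the stability space of $D^b(\mathrm{coh}\,X)$ containing the slope stability conditions. Let $M$ be the Frobenius manifold of $X$, and let $F_p$ be the mirror potential at $p\in M$. Under mirror symmetry an object $E$ determines a cycle, and we put
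$$Z_p(E)=\int_{[E]}e^{-F_p}\,\omega .$$
These functions are the deformed flat coordinates of $M$ (see Section \ref{sec:qh}).

\begin{theorem}\label{thm:ell}
Let $X$ be $\PP^1_{3,3,3}$, $\PP^1_{2,4,4}$ or $\PP^1_{2,3,6}$, so that $M=\C^{n-1}\times\HH$. There is a biholomorphism
$$\Phi:M\longrightarrow\Stab^\circ(X)$$
such that $\Phi(p)$ has central charge $Z_p$.
\end{theorem}

In the Fano case the K\"ahler parameter runs over the whole plane.

\begin{theorem}\label{thm:fano}
Let $X$ be $\PP^1_{2,2,a}$, $\PP^1_{2,3,3}$, $\PP^1_{2,3,4}$ or $\PP^1_{2,3,5}$, so that $M=\C^n$. There is a biholomorphism $\Phi:M\to\Stab^\circ(X)$ such that $\Phi(p)$ has central charge $Z_p$.
\end{theorem}

Thus $\Stab^\circ(X)$ carries a Frobenius structure whose potential counts orbi-spheres in $X$. The map also matches the special loci and the symmetries of the two sides. Write $\tau$ for the K\"ahler parameter and $t$ for the twisted coordinates.

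\begin{prop}\label{prop:main}
The map $\Phi$ has the following properties.
\begin{enumerate}
\item At $t=0$, the distance from $\Phi(\tau,0)$ to a slope stability condition (up to the action of $\C$) tends to $0$ as $\im\tau\to\infty$. If $X$ is elliptic, it is $0$ for all $\tau$.
\item Suppose that the critical values of $F_p$ have distinct imaginary parts. Far out on the Euler ray through $p$, the stable objects are exactly the shifts of the members of the exceptional collection given by the thimbles of $F_p$.
\item The translation $\tau\mapsto\tau+1$ corresponds to tensoring with a line bundle. If $X$ is elliptic, every modular transformation of $M$ corresponds, up to the action of $\C$, to an autoequivalence.
\end{enumerate}
\end{prop}

Our method does not classify stable objects. We first construct $\Phi$ far out on the Euler flow by gluing, and then extend it inwards by a Hartogs type argument. The main difficulty is the large radius limit, near which two critical values collide and the asymptotic description at infinity is not uniform. It obstructs the construction of $\Phi$ in the Fano case (Section \ref{sec:constr}), and its surjectivity in both cases (Section \ref{sec:proper}). We do not treat $\PP^1_{2,2,2,2}$ or the case $\chi<0$, and we make no claim about other components of the stability space.

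\section{Preliminaries}

In this section we collect what we need about stability conditions and about sheaves on $X$. We write $\CD=D^b(\mathrm{coh}\,X)$ and $K=K_0(\CD)\cong\Z^n$.

\subsection{Stability conditions}
All stability conditions $\sigma=(Z,\CP)$ are assumed to have the support property. A nonzero object $E$ has a mass $m(E)$ and extremal phases $\phi^\pm(E)$. We call
$$\log m(E),\qquad \pi\phi^+(E),\qquad -\pi\phi^-(E)$$
the \emph{basic functions} of $E$. The distance $d(\sigma,\sigma')$ is the supremum of the differences of all basic functions of all objects. For semistable $E$ put $w(E)=\log m(E)+\pi i\phi(E)$. A number $c\in\C$ acts on stability conditions by adding $c$ to $w$. This action and that of autoequivalences are isometric. For $W\in\Hom(K,\C)$ put
$$\|W\|_\sigma=\sup_{E\ne0}\frac{|W(E)|}{m_\sigma(E)} .$$
It suffices to take the supremum over stable objects.

We use the following facts from \cite[\S\S6--8]{B1} and \cite[\S3]{BM}. The metric $d$ induces the topology of $\Stab$, and $\sigma\mapsto Z$ is a local biholomorphism. There is a universal $\epsilon_0>0$ such that the ball $\|W-Z\|_\sigma<\epsilon_0$ lifts to a neighborhood of $\sigma$. A stable object remains stable under small deformations. A \emph{lift} of a map to $\Hom(K,\C)$ always means a continuous lift to $\Stab$. Two lifts over a connected space which agree at one point are equal.

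The next criterion is known (cf.\ \cite{FLZ}).

\begin{lemma}\label{lem:equal}
If $\sigma,\sigma'$ have the same central charge and $\CP'(\alpha,\alpha+1]\subset\CP(\alpha-1,\alpha+2]$ for some $\alpha$, then $\sigma=\sigma'$.
\end{lemma}

\begin{proof}
Let $\CA,\CA'$ be the hearts for the interval $(\alpha,\alpha+1]$. Taking orthogonals in the hypothesis gives $\CD^{\le-1}\subset\CD'^{\le0}$ and $\CD^{\ge1}\subset\CD'^{\ge0}$. Let $E\in\CA'$ and $F=H^{-1}_{\CA}(E)[1]$. The triangle $(\tau_{\ge0}E)[-1]\to F\to E$ shows that $F\in\CA'$. As $F\in\CA[1]$ as well, its central charge forces $F=0$. Dually $H^1_\CA(E)=0$. So $\CA'\subset\CA$, and the hearts are equal.
\end{proof}

\subsection{The maximum principle}
We write psh for plurisubharmonic, and allow the constant $-\infty$.

\begin{lemma}\label{lem:psh}
\begin{enumerate}
\item The basic functions of any object are psh on $\Stab$.
\item For a smooth path $\sigma_s$ we have $d(\sigma_0,\sigma_1)\le\int_0^1\|\dot Z_s\|_{\sigma_s}\,ds$.
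\item The function $(\sigma,W)\mapsto\log\|W\|_\sigma$ is psh.
\end{enumerate}
\end{lemma}

\begin{proof}
A continuous function is psh if at every point it is touched from below by a locally defined psh function. Let $F_1,F_2,\dots$ be the Harder--Narasimhan factors of $E$ at $\sigma$. Near $\sigma$ the new filtration refines the old one, so $\log m(E)\ge\log\sum|Z(F_j)|$, with equality at $\sigma$. Let $A$ be a stable subobject of $F_1$. It stays stable and $\Hom(A,E)\neq0$, so $\phi^+(E)\ge\phi(A)$, with equality at $\sigma$. The function $\phi(A)$ is pluriharmonic. The case of $\phi^-$ is dual, and (1) follows.

Along a path, each of these minorants has derivative at most $\|\dot Z\|_\sigma$ in absolute value at the point of contact. This bounds the Dini derivatives of the basic functions from below in both directions, which gives (2).

For (3), put $f_\epsilon(\sigma,W)=\sup_E|W(E)|/m_\sigma(E)^{1+\epsilon}$. This is a continuous function. If $A_j$ are the stable factors of $E$, then $\sum m(A_j)^{1+\epsilon}\le m(E)^{1+\epsilon}$, so stable objects suffice here too. They have only finitely many classes of bounded mass, and the ratio is small when the mass is large. Hence the supremum is attained at a stable object $A$. The function $\log|W(A)|-(1+\epsilon)\log|Z(A)|$ touches $\log f_\epsilon$ from below, so $\log f_\epsilon$ is psh. As $\epsilon\to0$ we have $f_\epsilon\to\|W\|_\sigma$ pointwise. Also $f_\epsilon\le\|W\|_\sigma\,\mathrm{sys}(\sigma)^{-\epsilon}$, where $\mathrm{sys}(\sigma)>0$ is the least mass of an object. So the sub-mean value inequality passes to the limit.
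\end{proof}

By (2), the lift of $W$ near $\sigma$ is within $2\|W-Z\|_\sigma$ of $\sigma$ if this number is small.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item Let $f:[0,1]\times\overline\Delta\to\Hom(K,\C)$ be a continuous family of holomorphic discs. Any lift of $f$ over $(\{0\}\times\overline\Delta)\cup([0,1]\times\partial\Delta)$ extends to $[0,1]\times\overline\Delta$.
\item A lift of a holomorphic map, defined outside an analytic subset of codimension at least two in a manifold, extends across this subset.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a norm on $\Hom(K,\C)$ and put $C(\sigma)=\max_{|W|=1}\|W\|_\sigma$. Then $\log C$ is continuous and psh, and the ball of radius $\epsilon_0/C(\sigma)$ about $Z$ lifts. In (1), the maximum principle bounds $C$ on every lifted disc by its maximum on $[0,1]\times\partial\Delta$. So the lift can be prolonged by steps of a fixed size. In (2), the pull-back of $\log C$ is locally bounded above near the analytic subset, since psh functions extend across it. So again balls of a fixed size lift.
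\end{proof}

\subsection{Sheaves on $X$}
References for this subsection are \cite{GL,LM,Me}. The category $\mathrm{coh}\,X$ is hereditary and connected, with Serre functor $\ST[1]$, where $\ST=-\otimes K_X$. Let $\langle\ ,\ \rangle$ be the Euler form. Let $x\in X$ be an ordinary point and $\delta=[\CO_x]$, so that $\langle v,\delta\rangle=\rk v=-\langle\delta,v\rangle$. We normalize $\deg\delta=1$.

The quadratic form $\langle v,v\rangle$ is positive semidefinite. Its radical is $\Z\delta$ if $\chi>0$. If $\chi=0$ the radical has rank two, and autoequivalences act transitively on its primitive vectors. In both cases $(\rk,\deg)$ is injective on the radical. An exceptional object is determined by its class up to an even shift. For an exceptional pair, $\Hom^\bullet$ is concentrated in one degree.

A stable object has only scalar endomorphisms, so it is a shifted sheaf whose class satisfies $\langle v,v\rangle\le1$. Such classes lie within a bounded distance of the real span of the radical. Hence, for every stability condition,
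\begin{equation}\label{eq:roots}
\|v\|\le C(|\rk v|+|\deg v|)\quad\text{for the class $v$ of any stable object.}
\end{equation}
For $\beta\in\HH$, the \emph{slope stability condition} $\sigma_\beta$ has heart $\mathrm{coh}\,X$ and central charge $-\deg+\beta\rk$.

\begin{lemma}\label{lem:isom}
Every isometry $\theta$ of $(K,\langle\ ,\ \rangle)$ is induced by an autoequivalence.
\end{lemma}

\begin{proof}
After composing with an autoequivalence we may assume $\theta\delta=\delta$. Then $\theta$ preserves the rank, and it commutes with $\ST$. The simple sheaves at the singular points give exactly the classes $v$ of rank $0$ with $\langle v,v\rangle=1$ whose $\ST$-orbit has sum $\delta$. So $\theta$ permutes them. As there are only three singular points, this permutation is realized by an automorphism of $X$ and a line bundle. We may therefore assume that $\theta$ fixes all classes of rank $0$. Then $\theta[\CO]-[\CO]$ has rank $0$ and is orthogonal to these classes, so it is $k\delta$ for some $k$. Thus $\theta$ is induced by $-\otimes\CO(kx)$.
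\end{proof}

\begin{lemma}\label{lem:slope}
Suppose that $\sigma$ has central charge $c(-\deg+\beta\rk)$ with $\beta\notin\R$. Suppose that $\ST$ preserves semistability and does not increase phases. Then $\beta\in\HH$ and $\sigma\in\C\cdot\sigma_\beta$.
\end{lemma}

\begin{proof}
We may assume $c=1$. If $A,B$ are semistable and $\phi(A)>\phi(B)$, then $\Ext^1(B,A)=\Hom(A,\ST B)^*=0$. So all Harder--Narasimhan filtrations split, and every indecomposable sheaf is semistable. Let $V$ be an indecomposable bundle and $T$ an indecomposable torsion sheaf. The $\ST$-orbit of $T$ is finite, so all its members have the same phase, which is an odd integer. One of them, $T'$, has $\Hom(V,T')\ne0$, and then $\Hom(T',\ST V[1])\ne0$. Hence $\phi(V)\le\phi(T)\le\phi(V)+1$. Both inequalities are strict because $Z(V)\notin\R$. So after an even shift, $\mathrm{coh}\,X\subset\CP(0,1]$.
\end{proof}

In particular, if $\chi=0$, every autoequivalence preserves $\bigcup_\beta\C\cdot\sigma_\beta$, because it commutes with $\ST$.

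\section{Quantum cohomology and the mirror potential}\label{sec:qh}

In this section we recall the mirror theorem for $X$ and draw the consequences which will be used later.

\subsection{The mirror theorem}
Let $t_0$, $t=(t_1,\dots,t_{n-2})$ and $2\pi i\tau$ be the coordinates on orbifold cohomology belonging to the unit, the twisted classes and the point class. Put $q=e^{2\pi i\tau}$. The coordinate $t_k$ of a class of age $j/a_i$ has weight $d_k=1-j/a_i$. We let $k$ also take the values $0$ and $\tau$, with $d_0=1$ and $d_\tau=0$.

The structure constants of the quantum product $\star$ are polynomial in $t$. In $q$ they are polynomial if $\chi>0$, and holomorphic for $|q|<1$ if $\chi=0$. Accordingly, $M$ is the set of all $(t_0,\tau,t)$ with $\tau\in\C$, respectively $\tau\in\HH$. Let $M_0=\{t_0=0\}$, with points written $(\tau,t)$. The flow of the Euler field $\mathcal E$ is
$$\zeta*(t_0,\tau,t)=\Bigl(e^\zeta t_0,\ \tau+\frac{\chi\zeta}{2\pi i},\ (e^{d_k\zeta}t_k)_k\Bigr).$$
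We write $R\cdot p=(\log R)*p$ for $R>0$. On $M_0$ put $\|p\|=\max(|q|^{1/\chi},|t_k|^{1/d_k})$, omitting the first term if $\chi=0$. Then $\|R\cdot p\|=R\|p\|$.

\begin{theorem}[\cite{R,IST} for $\chi>0$; \cite{ST,KS,MR,MS} for $\chi=0$]\label{thm:mirror}
There is a weighted homogeneous family of tame polynomials $F_p$ on $\C^\nu$, $p\in M$, such that $v\mapsto\partial_vF$ identifies $(T_pM,\star)$ with the Jacobian ring of $F_p$, and $\mathcal E$ with $F_p$. There is a form $\omega$, equal to $dx_1\cdots dx_\nu$ times a nowhere vanishing function of $\tau$, such that the integrals
$$Z_p(\alpha)=\int_\alpha e^{-F_p}\omega,\qquad\alpha\in\Lambda:=H_\nu(\C^\nu,\{\re F_p\gg0\};\Z),$$
identify $\Lambda\otimes\C$ with the space of solutions of
\begin{equation}\label{eq:qde}
\partial_k\partial_lZ=-\partial_{\partial_k\star\partial_l}Z,\qquad\partial_0Z=-Z.
\end{equation}
\end{theorem}

For $\chi>0$ we have $\omega=q^{-1}dx_1dx_2dx_3$ and
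\begin{equation}\label{eq:F}
F=s_0+\sum_{i=1}^3W_i(x_i)-q^{-1}x_1x_2x_3,\qquad W_i(x)=x^{a_i}+\sum_{j=1}^{a_i-1}s_{i,j}x^j .
\end{equation}
The coefficients $s$ are obtained from $(t_0,t)$ by a weighted homogeneous polynomial automorphism which depends polynomially on $q$.

For $\chi=0$, $F$ is the universal unfolding of the simple elliptic singularity $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$, in $3$, $2$ or $2$ variables. A positive multiple of $\tau$ is the modulus of the associated elliptic curve. At $t_0=t=0$ the integrals are the normalized periods of this curve, so that $Z=c(\ell_1+\tau\ell_2)$ with constant real linear forms $\ell_1,\ell_2$.

Since the differentials of solutions of \eqref{eq:qde} are flat sections, $p\mapsto Z_p$ is a local biholomorphism. The critical values $u_1,\dots,u_n$ of $F_p$ are the eigenvalues of $\mathcal E\star$. Liouville's formula gives, for a basis $\alpha_l$ of $\Lambda$,
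\begin{equation}\label{eq:wronski}
\det\bigl(\partial_kZ(\alpha_l)\bigr)=\mathrm{const}\cdot e^{-(u_1+\dots+u_n)} .
\end{equation}

Let $M^\circ$ be the locus where the $u_i$ are distinct. We use three further facts.

\smallskip
(M1) The critical space $\{(p,x):dF_p(x)=0\}$ is smooth and simply connected. Indeed, its equations can be solved for the coefficients of the linear terms of $F$.

(M2) The family is versal at every point. So outside a flow-invariant analytic set $\Sigma$ of codimension at least two, a point not in $M^\circ$ has exactly one double critical value. It comes from two Morse points (\emph{Maxwell type}) or from one $A_2$ point (\emph{caustic type}). See \cite[\S2]{HR}.

(M3) At $q=t_0=0$ the eigenvalues of $\mathcal E\star$ are $0,0,v_1(t),\dots,v_{n-2}(t)$. The $v_l$ are distinct and nonzero for generic $t$, and they all vanish only for $t=0$. For $\chi>0$ this is read off from \eqref{eq:F}, since the $v_l$ are the critical values of $W_1,W_2,W_3$. The degree zero invariants are sums of local contributions of the singular points, so the case $\chi=0$ follows from the cases $\PP^1_{2,2,a_i}$.

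\subsection{Thimbles and exceptional collections}
For $s\in[0,1]$ put $\lambda_s(u)=\im u+s\re u$. Call $s$ \emph{admissible} at $p$ if $\lambda_s$ separates the distinct critical values. For $p\in M^\circ$ the rays $u_i+(1-is)\R_{\ge0}$ then define thimbles $\Delta_i$. They form a basis of $\Lambda$, which we order by decreasing $\lambda_s(u_i)$. By stationary phase,
\begin{equation}\label{eq:asym}
Z_{R\cdot p}(\Delta_i)=\psi_i\,R^{-1/2}e^{-Ru_i}\bigl(1+O(R^{-1})\bigr),\qquad\psi_i\neq0,
\end{equation}
locally uniformly in $p$.

The thimbles can also be described by \eqref{eq:qde}. Let $(\ ,\ )$ be the Poincar\'e pairing and $\mu$ the grading operator. Then $y(R)=R^\mu\,\mathrm{grad}\,Z|_{R\cdot p}$ satisfies
\begin{equation}\label{eq:ode}
y'=(-\mathcal E\star_p+\mu/R)\,y,\qquad Z_{R\cdot p}=-R^{-1/2}(y,1).
\end{equation}
Let $f_i$ be an orthonormal eigenbasis of $\mathcal E\star_p$. In this basis $\mu$ is skew-symmetric. Up to sign and a fixed constant, $\Delta_i$ gives the unique solution asymptotic to $e^{-Ru_i}f_i$ in a sector of opening greater than $\pi$ bisected by $(1+is)\R_{>0}$. In particular $\psi_i=\pm\mathrm{const}\cdot(f_i,1)$.

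Up to sign and transposition, the Seifert form is a form on $\Lambda$ with $\langle\Delta_i,\Delta_i\rangle=1$ and $\langle\Delta_j,\Delta_i\rangle=0$ for $i<j$, in every such basis. Its Gram matrix is the Stokes matrix of \eqref{eq:ode}. When a critical value crosses the ray of another, the basis changes by a mutation. We call this a \emph{wall}.

One of these Gram matrices is that of a full exceptional collection in $\CD$, up to mutations and signs. For $\chi>0$ this is the theorem of Iwaki and Takahashi \cite{IT}. For $\chi=0$ it follows from the Thom--Sebastiani formula \cite[\S2.6]{HR} and the equivalence of $\CD$ with the derived category of $A_2^{\otimes3}$, $A_3\otimes A_3$ or $A_2\otimes A_5$ \cite{KLM}; see also \cite{U}. Transposition is harmless, because $\CD$ is self-dual.

We fix the resulting isometry $\Lambda\cong K$. By Lemma \ref{lem:isom} it is unique up to autoequivalences. Every ordered basis of thimbles now lifts to a full exceptional collection, uniquely up to shifts. We call its members thimbles as well.

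\begin{lemma}\label{lem:two}
If $p\in M_0$ and $\|p\|>0$, then $F_p$ has at least two distinct critical values.
\end{lemma}

\begin{proof}
For $\chi=0$ see \cite{J} and \cite[\S6]{HR}. Let $\chi>0$, and suppose that there is only one critical value. Thimbles coming from different critical points are then orthogonal. Since $\CD$ is connected, there is a single critical point, and its Milnor lattice is $K$. But a singularity with semidefinite form is simple or simple elliptic \cite{AGV}, so its radical cannot have rank one.
\end{proof}

\subsection{Symmetries and the large radius limit}\label{subsec:sym}
By a \emph{symmetry} we mean one of the following automorphisms $g$ of $M_0$, or a composition of them.
\begin{itemize}
\item[(S1)] The translation $\tau\mapsto\tau+1$.
\item[(S2)] The rotation $p\mapsto2\pi i*p$.
\item[(S3)] For $\chi=0$, a modular transformation.
\end{itemize}
In (S3), an element of $SL_2(\Z)$ identifies the singularities over two points of $\HH$. By equivariant versality it extends to a weighted homogeneous isomorphism of their unfoldings (see \cite[\S\S3--5]{HR}), whose Jacobian depends only on $\tau$. We compose it with the projection to $M_0$.

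Every symmetry commutes with the Euler flow. It induces an isometry $g_*$ of $K$ which takes thimbles to thimbles, and
$$Z_{gp}\circ g_*=c(p)\,Z_p$$
for a nowhere vanishing function $c$. The maps (S1) and (S2) preserve the Frobenius structure, so for them this follows from \eqref{eq:ode}, with $c=1$. For (S2), $g_*$ is the classical monodromy, which is $\pm\ST^{\pm1}$.

The system \eqref{eq:qde} has a logarithmic pole at $q=0$. Its residue is classical multiplication by the point class, which has rank one and square zero. Therefore
\begin{equation}\label{eq:Y}
dZ=\mathbf Y(q,t)\circ(1+\tau N),\qquad Z=Y(q,t)\circ(1+\tau N),
\end{equation}
where $\mathbf Y$ and $Y$ are holomorphic at $q=0$, and $\mathbf Y$ is invertible. Here $N^2=0$, $N$ has rank one, and $1-N$ is the isometry attached to (S1).

Since $\langle v+kNv,v+kNv\rangle$ does not depend on $k$, the image of $N$ lies in the radical. Changing the isometry $\Lambda\cong K$ if necessary, we assume that this image lies in $\Z\delta$. As $1-N$ is an isometry, $Nv=-\kappa\rk(v)\delta$ for a nonzero integer $\kappa$.

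Put $Y_0=Y(0,0)$. The $\tau$-row of $\mathbf Y(0,0)$ is $Y_0N$, so $Y_0(\delta)\ne0$. Apply (S2) at $t=0$ and let $q\to0$. This shows that $Y_0$ is $\ST$-invariant on classes of rank $0$, so on these it is a multiple of $\deg$. Hence
\begin{equation}\label{eq:Z0}
Z^0_\tau:=Y_0\circ(1+\tau N)=c_0(-\deg+\beta\rk),\qquad\beta=\kappa\tau+b,
\end{equation}
with constants $c_0\ne0$ and $b$. If $\chi=0$, then $Z_{(\tau,0)}=Z^0_\tau$ and $b$ is real, by the description of $Z_{(\tau,0)}$ as a period map.

\section{Stability conditions at infinity}

In this section we construct $\Phi$ far out on the Euler flow, away from $\Sigma$.

\subsection{Gluing}
Gluing along a semiorthogonal decomposition with well separated phases is due to Macr\`i \cite{Ma} and Collins--Polishchuk \cite{CP}. We need a version in which a gap in mass may replace a gap in phase. The same principle appears in \cite{BPPW}.

Fix $\CD=\langle\CD_1,\dots,\CD_k\rangle$, where each block $\CD_b$ is the derived category of the quiver $A_1$, $A_1\sqcup A_1$ or $A_2$. Let $\CF$ be a finite set representing the indecomposable objects of the blocks up to shift. Suppose we are given stability conditions $\sigma_b$ on $\CD_b$, numbers $w_b\in\C$, $r\ge1$ and $s\in(0,1]$, such that
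\begin{itemize}
\item[(G1)] $|\log m(F)-\re w_b|\le r$ and $|\pi\phi^\pm(F)-\im w_b|\le r$ for $F\in\CF\cap\CD_b$;
\item[(G2)] $\lambda_s(w_b-w_a)\ge Lr$ for $a<b$.
\end{itemize}
Let $Z$ be the direct sum of the central charges. Call $\alpha\in\R$ \emph{good} if its distance from all phases of stable objects of the blocks exceeds $1/10n$. Good numbers exist and form an open set.

Put $\CN_b=\langle\CD_1,\dots,\CD_b\rangle$. By \cite[\S1.4]{BBD} there is a unique $t$-structure on $\CD$ which restricts to each $\CN_b$ and induces the heart $\CP_b(\alpha,\alpha+1]$ on $\CN_b/\CN_{b-1}\cong\CD_b$. Let $\CB^\alpha$ be its heart. Its simple objects are the intermediate extensions
\begin{equation}\label{eq:simple}
S_A=\mathrm{Cone}(Q_A\to A),\qquad Q_A=\tau_{\le0}\,i^!A .
\end{equation}
Here $A$ is a simple object of $\CP_b(\alpha,\alpha+1]$, and $i^!$ is the right adjoint of $\CN_{b-1}\subset\CN_b$. The $S_A$ generate $\CD$, so $\CB^\alpha$ is a bounded heart of finite length.

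\begin{lemma}\label{lem:glue}
There is a constant $L$, depending only on the decomposition and $\CF$, with the following property. Under (G1) and (G2), for every good $\alpha$ there is a stability condition $\sigma=(Z,\CP)$ with $\CP(\alpha,\alpha+1]=\CB^\alpha$. It does not depend on $\alpha$, and it depends continuously on the $\sigma_b$. Moreover:
\begin{enumerate}
\item $\|W\|_\sigma\le C\max_b\|W|_{\CD_b}\|_{\sigma_b}$ for all $W$.
\item Suppose that each $\CD_b$ is generated by one exceptional object $E_b$, and that $\im(w_b-w_a)\ge Lr$ for $a<b$. Then the $\sigma$-stable objects are the shifts of the $E_b$, and $w(E_b)$ is the same for $\sigma$ as for $\sigma_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\alpha\in[0,1)$. Implied constants depend only on the decomposition and $\CF$. Put $k_b=-\im w_b/\pi$. Say that an object has \emph{level} $k$ if it is an iterated extension of $O(1)$ objects $F[j]$ with $F\in\CF$ and $j=k+O(r)$. We prove the following by induction on $b$.
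\begin{itemize}
\item[(i)] If $A$ is a simple object of the block $b$, then $S_A$ has level $k_b$.
\item[(ii)] The object $Q_A$ is an iterated extension of $O(1)$ shifts of objects $S_{A'}$, where $A'$ belongs to a block $a<b$ with $\im(w_b-w_a)\le O(r)$.
\item[(iii)] Each $F\in\CF\cap\CD_b$ is an iterated extension of $O(1)$ objects $S_{A'}[j]$, where $A'$ belongs to a block $a\le b$ and $j=-k_a+O(r)$.
\end{itemize}
By (G1), $A=F[j]$ with $F\in\CF$ and $j=k_b+O(r)$. The object $i^!F$ is one of finitely many fixed objects of $\CN_{b-1}$. By (iii) for the earlier blocks, $i^!A$ is an iterated extension of $O(1)$ objects $S_{A'}[j']$ with $j'=k_b-k_a+O(r)$. The composition factors of its cohomology objects are among these. So $Q_A$ is built from some of those with $j'\ge0$, which gives (ii). By (i) for the earlier blocks, each such $S_{A'}[j']$ has level $k_b$, which gives (i). Finally, each $F\in\CF\cap\CD_b$ is an extension of at most two objects $A[j]$ with $j=-k_b+O(r)$. Each $A$ is an extension of $Q_A$ and $S_A$, which gives (iii).

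For the blocks $a$ occurring in (ii), (G2) gives $\re(w_b-w_a)\ge(L-O(1))r$. By (G1) and induction,
$$Z(S_A)=Z(A)\bigl(1+O(e^{-(L-O(1))r})\bigr).$$
For large $L$, the numbers $Z(S_A)$ therefore lie in the half-plane belonging to $(\alpha,\alpha+1)$, at a definite angle from its boundary. This defines $\sigma$. It also shows that the modulus of the central charge of an object of $\CB^\alpha$ is at least a fixed multiple of the sum of $|Z(S_A)|$ over its composition factors. Together with (ii), this gives (1).

If $\alpha<\alpha'<\alpha+1$ are good, then $\CB^{\alpha'}$ lies in the extension closure of $\CB^\alpha$ and $\CB^\alpha[1]$, because gluing preserves inclusions of aisles. Lemma \ref{lem:equal} shows that $\sigma$ is independent of $\alpha$. Continuity holds because $\CB^\alpha$ is locally constant in the $\sigma_b$. In case (2), all $Q_A$ vanish by (ii), and there are no extensions between the simple objects. So $\CB^\alpha$ is semisimple.
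\end{proof}

We say that $\sigma$ is \emph{glued} from the $\sigma_b$. By the uniqueness of the $t$-structure, $\CB^\alpha$ can be computed by first gluing some adjacent blocks.

\subsection{Gradings of thimbles}
To glue thimbles we must fix their phases, and not only their central charges. Let $p\in M^\circ$, let $x$ be a critical point with value $u$, and let $s$ be admissible. A \emph{grading} is a pair $(E,\ell)$, where $E$ is an exceptional object whose class is an oriented thimble at $x$, and $e^\ell$ is its coefficient $\psi$ in \eqref{eq:asym}. We identify $(E,\ell)$ with $(E[1],\ell+\pi i)$. The gradings form a torsor under $\Z$, acting by $\ell\mapsto\ell+2\pi i$.

Let $\CN$ be generated by the thimbles whose critical values have real part greater than $\re u$. All rays run to the right. So $\CN$ does not change when $s$ varies, or when $p$ varies slightly and we follow the same critical points. Under such variations, the thimble at $x$ changes only by mutations through objects of $\CN$. We transport $(E,\ell)$ to the pair $(E',\ell')$ for which $E'\cong E$ in $\CD/\CN$ and $\ell'$ is the continuation of $\ell$. This defines a local system of torsors on the part of the critical space lying over $M^\circ$.

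\begin{lemma}\label{lem:grading}
This local system has a global section.
\end{lemma}

\begin{proof}
By (M1), it suffices to show that the monodromy is trivial near each point $(p_*,x)$ with $p_*\notin\Sigma$. Choose $s$ admissible at $p_*$. If $x$ is a Morse point, then $\psi$ is a holomorphic unit near $(p_*,x)$. The only possible walls involve a Maxwell partner of $x$, and mutation through an orthogonal object changes nothing. So the monodromy is trivial.

If $x$ is an $A_2$ point, then in suitable local coordinates
\begin{equation}\label{eq:normal}
F=u_0(p)+\tfrac13x_1^3-\xi(p)x_1+x_2^2+\dots+x_\nu^2 .
\end{equation}
The two colliding thimbles generate a block which does not depend on $p$. It contains the classes of the three Airy contours, each with $\langle v,v\rangle=1$. So the two thimbles have Euler pairing $\pm1$. There is therefore an equivalence of the block with $D^b(A_2)$ under which these contours are the classes of the objects $F_j$ of the Appendix. The coefficients $\psi$ differ from those of the Airy integral by the values of a holomorphic unit at the two critical points. Hence our local system is isomorphic to that of the Airy integral, which is trivial by Lemma \ref{lem:airy}(3).
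\end{proof}

We fix a section from now on. For a graded thimble $(E_i,\ell_i)$ and large $R$, we give $\langle E_i\rangle$ the stability condition in which $w(E_i)$ is the logarithm of $Z_{R\cdot p}(E_i)$ satisfying
\begin{equation}\label{eq:w}
w(E_i)=-Ru_i-\tfrac12\log R+\ell_i+o(1).
\end{equation}

\subsection{The map at infinity}

\begin{prop}\label{prop:inf}
There are an open set $\Omega\subset M_0$ and a lift $\Phi$ of $Z$ over $\Omega$ with the following properties.
\begin{enumerate}
\item Every $p\in M_0\setminus\Sigma$ has a neighborhood $U$ with $\zeta*U\subset\Omega$ for all $\zeta$ with sufficiently large real part.
\item If $p\in M^\circ\cap M_0$, $s\in(0,1]$ is admissible and $R$ is large, then $\Phi(R\cdot p)$ is glued from the graded thimbles with \eqref{eq:w}.
\item Let $g$ be a symmetry and $G$ an autoequivalence inducing $g_*$. Then $\Phi(gp)=\tilde c(p)\cdot G\Phi(p)$ far out on each ray, where $\tilde c$ is a continuous logarithm of $c$.
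\end{enumerate}
\end{prop}

\begin{proof}
\emph{Charts.} Let $p_*\notin\Sigma$ with $\|p_*\|=1$, and let $s\in(0,1]$ be admissible at $p_*$. Grouping the nearby thimbles by their critical values $u_b$ at $p_*$ gives a decomposition into blocks. For $p$ near $p_*$ with $\|p\|=1$, and large $R$, we define $\sigma_b$ with central charge $Z_{R\cdot p}$. On blocks of type $A_1$ or $A_1\sqcup A_1$ we use \eqref{eq:w}.

On a block of type $A_2$ we use \eqref{eq:normal} and the notation of the Appendix. Put $\Xi=R^{2/3}\xi(p)$. The uniform saddle point expansion of Chester, Friedman and Ursell \cite{CFU} gives a constant $a\neq0$ with
$$Z_{R\cdot p}(F_j)=a\,R^{-1/3}e^{-Ru_0(p)}A_\Xi(F_j)\,(1+o(1))\qquad(p\to p_*,\ R\to\infty),$$
uniformly for $|\arg\Xi_j|\le2\pi/3$. In that sector $\Ai$ has no zeros, and the term containing $\Ai'$ has relative size $O(R^{-1/3}+|\xi|^{1/2})$. By Lemma \ref{lem:airy}(1), $Z_{R\cdot p}$ is the central charge of a small deformation $\sigma_b$ of
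$$\bigl(\log a-\tfrac13\log R-Ru_0(p)\bigr)\cdot\Theta(\Xi).$$
We choose $\log a$ so that the gradings of Lemma \ref{lem:airy}(3) agree with our section.

Take $w_b=-Ru_b$ and $r=\epsilon R$. Condition (G2) holds if $\epsilon$ is small. Condition (G1) holds if $p$ is close enough to $p_*$ and $R$ is large, by \eqref{eq:w} and Lemma \ref{lem:airy}(2). Gluing gives a lift of $Z$ over a set $\{R\cdot p:p\in U,\ R>R_0\}$.

\emph{Compatibility.} We first compare two admissible values of $s$ at a point of $M^\circ$. Since lifts are unique, we may perturb the point. So it suffices to cross a wall $s_0$ which involves only one pair, say $u_j\in u_i+(1-is_0)\R_{>0}$. For $s>s_0$ the pair is $(E_j,E_i)$. For $s<s_0$ it is $(E_i',E_j)$, where
$$E_i'=\mathrm{Cone}\bigl(\Hom^\bullet(E_j,E_i)\otimes E_j\to E_i\bigr).$$
We have $w(E_i')-w(E_i)\to0$, and the phase of $E_j$ exceeds that of $E_i$ by a positive multiple of $R$, up to $O(1)$. Let $E_i[k_i]$ and $E_j[k_j]$ be the shifts with phase in $(\alpha,\alpha+1)$, so that $k_i\gg k_j$. Apply \eqref{eq:simple} to this pair. In the first order the truncation removes nothing, and in the second order it removes everything. In both cases the simple objects are $E_j[k_j]$ and $E_i'[k_i]$. So the two hearts $\CB^\alpha$ agree, and hence so do the two stability conditions.

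Next consider a chart centered at $p_*\notin M^\circ$. The set of $p\in U\cap M^\circ$ on whose ray it eventually agrees with the charts centered in $M^\circ$ is open and closed. We may take $U\cap M^\circ$ connected, so it suffices to find one such $p$. In the Maxwell case any $p$ will do. In the caustic case take $\xi(p)<0$. Then $F_1$ and $F_{-1}$ are the thimbles, and $\sigma_b$ is glued from them as in Lemma \ref{lem:glue}(2).

Any two charts now agree far out on each common ray, hence on the whole of their overlap. This defines $\Phi$, and (2) holds.

For (3), the rule $(E,\ell)\mapsto(GE,\ell+\log c)$ carries our section to another section. The two differ by a constant, since the critical space is connected. Property (3) follows from (2).

By (3) for (S1), we may enlarge $\Omega$ so that it is invariant under $\tau\mapsto\tau+1$. Let $h$ be a common denominator of the $d_k$ and $\chi$. Then $2\pi ih$ acts as an integer translation of $\tau$. So (1) follows from the compactness of $\{0\le\im\zeta\le2\pi h\}$ in the imaginary direction.
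\end{proof}

For (S1) and (S2) the function $\tilde c$ is a constant in $2\pi i\Z$, and we absorb it into $G$ as a shift.

\section{Construction of the map}\label{sec:constr}

In this section we extend $\Phi$ to all of $M$. The argument is modeled on Hartogs' theorem on the radius of convergence.

For $p\in M_0\setminus\Sigma$, let $\rho(p)$ be the infimum of all $x\in\R$ such that $\zeta\mapsto\Phi(\zeta*p)$ extends to a lift of $Z_{\zeta*p}$ over the half-plane $\re\zeta>x$. Clearly
\begin{equation}\label{eq:hom}
\rho(\zeta*p)=\rho(p)-\re\zeta .
\end{equation}

\begin{lemma}
The function $\rho$ is psh, and hence extends to a psh function on $M_0$.
\end{lemma}

\begin{proof}
Suppose $\rho(p)<x$. A lift over a compact rectangle in $\re\zeta\ge x$ persists when $p$ is moved slightly. By Proposition \ref{prop:inf}(1) and the equivariance under $\zeta\mapsto\zeta+2\pi ih$, so does the lift over the whole half-plane, and it depends continuously on $p$. Thus $\rho$ is upper semicontinuous.

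Let $p(z)$, $|z|\le1$, be a holomorphic disc in $M_0\setminus\Sigma$. Let $f$ be a polynomial with $\rho(p(z))<\re f(z)$ for $|z|=1$. Consider the discs $z\mapsto(f(z)+\zeta)*p(z)$ for $\re\zeta\ge0$. Their boundaries all lift, and the whole disc lifts when $\re\zeta$ is large. By Lemma \ref{lem:lift}(1) all these discs lift, compatibly. Hence $\rho(p(0))\le\re f(0)$.
\end{proof}

We will show that $\rho\equiv-\infty$. In the elliptic case this is immediate. As $\re\zeta\to-\infty$, the point $\zeta*(\tau,t)$ tends to $(\tau,0)$, near which $\rho$ is bounded above. By \eqref{eq:hom}, $\rho(\tau,t)=-\infty$.

In the Fano case the flow runs into the large radius limit, so we need an estimate there. Choose a torus $\mathbb T=\{|t_k|=r_k\}$ on which $v_1,\dots,v_{n-2}$ are distinct and nonzero. This is possible because a nonzero polynomial has no zeros on a torus where one of its monomials dominates.

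\begin{lemma}\label{lem:threshold}
Let $\chi>0$. For $t\in\mathbb T$ and small $|q|$ we have $\rho(\tau,t)\le C+\frac32\log|q|^{-1}$.
\end{lemma}

\begin{proof}
On $\mathbb T$ the coefficients $s_{i,1}$ in \eqref{eq:F} are nonzero for small $q$. Two critical points have coordinates of size $|q|^{1/2}$. Their critical values are $\pm2(q\,s_{1,1}s_{2,1}s_{3,1})^{1/2}+O(q)$, and their Hessians have size $|q|^{-3/2}$. The other critical points have values $v_l+O(q)$ and Hessians of size $|q|^{-2}$. So $|\psi_i|\asymp|q|^{-1/4}$ for the first two, and $|\psi_i|\asymp1$ for the rest.

The number $(f_i,\partial_k)$ is $(f_i,1)$ times an eigenvalue of $\partial_k\star$, so $f_i=O(|q|^{-1/4})$. Thus the entries of $\mu$ in the basis $f_i$ are at most $V=C|q|^{-1/2}$. The gaps between the critical values are at least $\gamma=c|q|^{1/2}$.

Cover $\{0\le\re\tau\le1\}\times\mathbb T$ by finitely many small connected sets. On each of them choose $s\in(0,1]$ so that, for all small $|q|$, all differences $u_i-u_j$ make a definite angle with the line $(1-is)\R$. On each set the thimbles are then constant, and $\ell_i=O(\log|q|^{-1})$.

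Write the solution of \eqref{eq:ode} belonging to $\Delta_i$ as a constant times $e^{-Ru_i}\sum h_jf_j$. Then
$$h_i=1+\int_\infty^R(\mu h)_i\frac{dR'}{R'},\qquad h_j=\int_\infty^Re^{-(u_j-u_i)(R-R')}(\mu h)_j\frac{dR'}{R'}\quad(j\ne i).$$
As usual \cite{W}, we solve these equations in a translate of the sector which characterizes $\Delta_i$. We integrate along rays on which the kernel decays at a rate proportional to $|u_j-u_i|$. The diagonal of $\mu$ vanishes, so successive approximation converges for $|R|\ge CV^2/\gamma$. It gives $h_j=O(V/\gamma R)$ for $j\neq i$ and $h_i=1+O(V^2/\gamma R)$. Hence \eqref{eq:asym} holds with relative error $O(|q|^{-3/2}R^{-1})$.

Now let $R\ge C|q|^{-3/2}$ with $C$ large. Take $w_i=w(E_i)$ and $r=1$ in Lemma \ref{lem:glue}. For $i<j$ we have $\lambda_s(w_j-w_i)\ge cR|q|^{1/2}-O(\log|q|^{-1})$, so (G2) holds. Gluing therefore gives a lift along the whole ray $R\ge C|q|^{-3/2}$, continuous in all parameters and equal to $\Phi$ for large $R$. The imaginary part of the Euler flow preserves $|q|$ and $\mathbb T$, and the lemma follows.
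\end{proof}

Fix $\tau$, and let $t\in\mathbb T$. The point $(\tau,(R^{d_k}t_k)_k)$ equals $R\cdot(\tau',t)$, where $\tau'$ has parameter $q'=qR^{-\chi}$. By \eqref{eq:hom} and Lemma \ref{lem:threshold},
$$\rho\bigl(\tau,(R^{d_k}t_k)_k\bigr)\le C'+\bigl(\tfrac32\chi-1\bigr)\log R .$$
Since $\chi\le\frac12$, the right side tends to $-\infty$. The maximum principle on polydiscs gives $\rho(\tau,\cdot)\equiv-\infty$.

In both cases, then, $\Phi$ extends along every orbit in $M_0\setminus\Sigma$. It extends across $\Sigma$ by Lemma \ref{lem:lift}(2), and to $M$ by $\Phi(t_0,p)=(-t_0)\cdot\Phi(p)$. It is a local biholomorphism, because $Z$ is. Proposition \ref{prop:inf}(3) holds everywhere, by uniqueness of lifts. Proposition \ref{prop:main}(2) follows from Lemma \ref{lem:glue}(2), with $s$ small.

\section{The large radius limit}

In this section we identify $\Phi$ near $q=t=0$, and deduce a Lipschitz bound which is uniform as $q\to0$.

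\subsection{Slope stability}
Let $|\re\tau|\le2$ and let $\im\tau$ be large. By \eqref{eq:roots} and \eqref{eq:Z0}, the class $v$ of any stable object, for any stability condition, satisfies
$$\|v\|+|\tau|\,|\rk v|\le C\,|Z^0_\tau(v)| .$$
Combining this with \eqref{eq:Y}, we find $\epsilon_1>0$ such that for $|q|,|t|\le\epsilon_1$ and $\sigma=\Phi(\tau,t)$,
\begin{equation}\label{eq:origin}
\|Z-Z^0_\tau\|_\sigma\le C(|q|+|t|),\qquad\|\partial_kZ\|_\sigma\le C,\qquad\|\partial_\tau Z\|_\sigma\le\frac{C}{\im\tau}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:main}(1) and (3)]
Let $\sigma=\Phi(\tau,0)$ with $|\re\tau|\le1$ and $\im\tau$ large. The symmetries (S1) and (S2) move this point to $(\tau+1,0)$ and $(\tau+\chi,0)$. By \eqref{eq:origin} and Lemma \ref{lem:psh}(2), the corresponding autoequivalences move $\sigma$ by a small distance. They have the form $(-\otimes\CO(jx))[k]$ and $\ST^{\pm1}[k']$. Considering the phases of $\CO_x$, we get $k=k'=0$. With Proposition \ref{prop:inf}(3), this proves (3).

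By \eqref{eq:origin}, $\sigma$ has a deformation $\sigma'$ with central charge $Z^0_\tau$ at distance $O(|q|)$. Then $\ST\sigma'$ is close to $\sigma'$. Its central charge is obtained from $Z^0_\tau$ by replacing $\beta$ with $\beta-\chi$, which is a real linear map of $\C$ close to the identity. By Lemma \ref{lem:equal}, $\ST\sigma'$ is the image of $\sigma'$ under the corresponding element of $\widetilde{GL}{}_2^+(\R)$. So $\ST$ preserves $\sigma'$-semistability and changes phases only slightly.

If $\chi=0$, phases are unchanged. Let $\chi>0$. If $\im\beta<0$, then $\ST^{-1}$ strictly decreases the phase of every semistable bundle $V$. This is impossible, since such a bundle exists and $\Hom(V,\ST^{-j}V)\ne0$ for some $j>0$. So $\im\beta>0$, and $\ST$ does not increase phases.

Lemma \ref{lem:slope} now gives $\sigma'=c\cdot\sigma_\beta$, where $c$ is a logarithm of $c_0$. It is independent of $\tau$ by continuity. If $\chi=0$, then $\Phi(\tau,0)$ and $c\cdot\sigma_{\kappa\tau+b}$ are lifts of the same map on $\HH$, so they agree everywhere.
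\end{proof}

In particular, $\Phi$ takes values in $\Stab^\circ(X)$.

\subsection{A uniform Lipschitz bound}
If $\chi=0$, fix $y_1>0$ and consider only points with $\im\tau\ge y_1$. Constants may depend on $y_1$.

\begin{prop}\label{prop:lip}
We have $\|\partial_kZ\|_{\Phi(p)}\le C(1+\|p\|)^{1-d_k}$ for all $k$ and $p\in M_0$. Consequently, if $\|p\|,\|p'\|\le2$ and $R\ge1$, then
\begin{equation}\label{eq:lip}
d\bigl(\Phi(R\cdot p),\Phi(R\cdot p')\bigr)\le CR\,|p-p'|,
\end{equation}
where $|p-p'|$ is the Euclidean distance in the coordinates $(\tau,t)$.
\end{prop}

\begin{proof}
The function $f=\log\|\partial_kZ\|_{\Phi}$ is psh by Lemma \ref{lem:psh}(3), and it is periodic in $\tau$. By \eqref{eq:origin} and compactness, it is bounded above on $\{\|p\|\le\epsilon\}$ for some $\epsilon>0$.

Let $p\in M^\circ$. The function $x\mapsto\max_{\re\zeta=x}f(\zeta*p)$ is convex, since $f(\zeta*p)$ is subharmonic and periodic in $\im\zeta$. Differentiating \eqref{eq:asym} gives $\partial_kZ(E_i)/Z(E_i)=O(R^{1-d_k})$ at $R\cdot p$. By Lemma \ref{lem:glue}(1), our convex function is at most $(1-d_k)x+O(1)$ as $x\to\infty$. So its slope is at most $1-d_k$ everywhere. Starting from the value of $x$ at which $\|x*p\|=\epsilon$, we get the first claim on $M^\circ$, with a constant independent of $p$. It holds on $M_0$ by continuity. The second claim follows from Lemma \ref{lem:psh}(2).
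\end{proof}

\section{Properness and the proof of the main theorems}\label{sec:proper}

In this section we show that $\Phi$ is proper, and then complete the proofs. Let $\CS$ be the orbit of a fixed slope stability condition under $\C$ and the autoequivalences attached to symmetries. Every member of $\CS$ has the form $c\cdot\sigma_\beta$, by the remark after Lemma \ref{lem:slope} if $\chi=0$, and because these autoequivalences are twists by line bundles if $\chi>0$.

\begin{prop}\label{prop:escape}
Let $p_j=(\tau_j,t_j)\in M_0$ have bounded $\re\tau_j$, and $\im\tau_j\ge y_1$ if $\chi=0$. If $p_j$ leaves every compact set, then $d(\Phi(p_j),\CS)$ is unbounded.
\end{prop}

After passing to a subsequence, one of three cases occurs. Either $\|p_j\|$ is bounded and $\im\tau_j\to\infty$, or $p_j=R_j\cdot\hat p_j$ with $\|\hat p_j\|=1$ and $R_j\to\infty$. In the latter case, either $\hat p_j$ converges in $M_0$, or its $q$-coordinate tends to $0$ and its $t$-coordinate converges. We treat these cases in turn.

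\subsection{Bounded twisted coordinates}
Let $\mathrm{sp}(\sigma)$ be the least $r$ such that the objects of mass at most $r$ span $K\otimes\Q$. The function $\log(\mathrm{sp}/\mathrm{sys})$ is $2$-Lipschitz and constant on $\CS$. At $\sigma_\beta$ it is at least $\log\im\beta$, since $\CO_x$ has mass $1$ and every object of nonzero rank has mass at least $\im\beta$. By Proposition \ref{prop:lip} and Proposition \ref{prop:main}(1), $\Phi(p_j)$ is within a bounded distance of $c\cdot\sigma_{\beta(\tau_j)}$. So $d(\Phi(p_j),\CS)\to\infty$.

\subsection{Directions with $q\neq0$}
Let $\hat p_j\to p_*$. The function $D(\sigma)=d(\sigma,\ST\sigma)$ is $2$-Lipschitz and constant on $\CS$. We show that $D(\Phi(p_j))\to\infty$.

By Lemma \ref{lem:two}, the critical values at $p_*$ fall into two nonempty groups separated by a gap $c>0$, either in real part or in imaginary part. Choose $p'$ within $\epsilon$ of $p_*$ whose critical values have distinct imaginary parts, and for which the gap is still at least $c/2$. For large $R$, the stable objects of $\Phi(R\cdot p')$ are the shifts of the thimbles $E_i$, and $w(E_i)=-Ru_i+O(\log R)$. The Harder--Narasimhan filtration of an object is its decomposition along the exceptional collection, so it does not depend on $R$.

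Let $\CN$ be generated by the thimbles of the group with larger real, respectively imaginary, part. If $\ST^{-1}\CN\subset\CN$, then Serre duality makes the admissible subcategory $\CN$ a direct summand of $\CD$, which is impossible. So for some $E_i\in\CN$, the object $\ST^{-1}E_i$ has a stable factor from the other group. Then $\log m$, respectively $\pi\phi^+$, is larger for $\ST^{-1}E_i$ than for $E_i$ by at least $cR/3$. By \eqref{eq:lip},
$$D(\Phi(p_j))\ge cR_j/3-O(\epsilon R_j),$$
which tends to infinity if $\epsilon$ is small.

\subsection{Directions at the large radius limit}
Let $\hat p_j=(\hat\tau_j,\hat t_j)$ with $\im\hat\tau_j\to\infty$ and $\hat t_j\to t_*\ne0$. Here the asymptotic formula \eqref{eq:asym} says nothing about $\Phi(p_j)$, since $\hat\tau_j$ may grow arbitrarily fast compared with $R_j$. We apply it on a small circle around $q=0$ instead, and reach the inside of the circle by the maximum principle.

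Fix $\epsilon>0$. Below, $R$ is large in terms of $\epsilon$, and the implied constants in $O(\epsilon R)$ depend on neither. By (M3), $c:=\max_l|v_l(t_*)|>0$. Choose $t'$ within $\epsilon$ of $t_*$ so that $0$ and the numbers $v_l:=v_l(t')$ have distinct imaginary parts. Choose $y$ so large that, for $\im\tau\ge y$, the critical values at $(\tau,t')$ differ from their limits at $q=0$ by less than $\epsilon$, and by less than a third of the gaps between these imaginary parts. Call the two critical values near $0$ \emph{central}. Put
$$I=\{(\tau,t'):\im\tau=y,\ 0\le\re\tau\le1\}.$$

\emph{Step 1: torsion thimbles.} The horizontal ray from the critical value near $v_l$ meets no other critical value as long as $\im\tau\ge y$. So the class of its thimble is constant along $I$, hence fixed by $1-N$, hence of rank $0$. After a shift, this thimble is an exceptional torsion sheaf $T_l$. The two central thimbles are adjacent in the collection. They generate a subcategory $\mathcal C$ which is determined by the $T_l$, and so is constant along $I$. It contains $\CO_x$, which is orthogonal to all $T_l$ on both sides.

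Put $v(T_l)=v_l$, and $v(E)=0$ for $E\in\mathcal C$. We claim that if $E$ is one of the $T_l$ or a fixed nonzero object of $\mathcal C$, then on $R\cdot I$
\begin{equation}\label{eq:pin}
\log m(E)=-R\re v(E)+O(\epsilon R),\qquad\pi\phi^\pm(E)=-R\im v(E)+O(\epsilon R).
\end{equation}
Indeed, choose finitely many points very close to $I$, coming within $\epsilon$ of every point of $I$, at which all critical values have distinct imaginary parts. On their rays \eqref{eq:pin} follows from Proposition \ref{prop:main}(2) and \eqref{eq:w}. It then holds on $R\cdot I$ by \eqref{eq:lip}.

\emph{Step 2: upper bounds.} Let $E$ be $T_l$ or $\CO_x$. Its basic functions at $R\cdot(\tau,t')$ are subharmonic in $\tau$. They are periodic, because $E$ is invariant under $-\otimes\CO(x)$. For fixed $R$ they are bounded as $\im\tau\to\infty$, by Proposition \ref{prop:lip} and Proposition \ref{prop:main}(1). So they satisfy the maximum principle on the punctured disc $\im\tau\ge y$. There we obtain the upper bound for $\log m(E)$ in \eqref{eq:pin}. Since $\phi^-\le\phi^+$, we also obtain both estimates for the phases.

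\emph{Step 3: lower bounds.} Choose $E'\in\mathcal C$ of nonzero rank. The classes of the $T_l$, $\CO_x$ and $E'$ form a basis of $K\otimes\Q$. In the determinant \eqref{eq:wronski} for this basis we may replace $[E']$ by $(1-\tau N)[E']$, since the difference is a multiple of $\delta$.

By \eqref{eq:Y}, the new column is $\mathbf Y[E']$, which is holomorphic across $q=0$. On $R\cdot I$ it is at most $e^{O(\epsilon R)}$, by \eqref{eq:pin} and Proposition \ref{prop:lip}. So the same bound holds for $\im\tau\ge y$. The column of $E=T_l$ or $\CO_x$ is at most $CR\,m(E)$. The modulus of the determinant is $\exp(-R\sum\re v_l+O(\epsilon R))$. Hence
$$\log m(\CO_x)+\sum_l\log m(T_l)\ge-R\sum_l\re v_l-O(\epsilon R).$$
The right side is the sum of the upper bounds from Step 2, up to $O(\epsilon R)$. So each of those bounds is sharp, and \eqref{eq:pin} holds for $T_l$ and $\CO_x$ at all points $R\cdot(\tau,t')$ with $\im\tau\ge y$.

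\emph{Step 4: conclusion.} By \eqref{eq:lip}, the estimates \eqref{eq:pin} hold for these objects at $p_j$, with $R=R_j$, for all large $j$. For small $\epsilon$ there is an $l$ with $|v_l|\ge c/2$. For every member of $\CS$, the objects $T_l$ and $\CO_x$ are semistable, and $w(T_l)-w(\CO_x)=\log\deg T_l$ is a constant. Therefore
$$d(\Phi(p_j),\CS)\ge cR_j/8-O(\epsilon R_j),$$
which tends to infinity if $\epsilon$ is small. This completes the proof of Proposition \ref{prop:escape}. \qed

\subsection{Proof of Theorems \ref{thm:ell} and \ref{thm:fano}}
We first show that $\Phi$ is proper. Suppose that $\Phi(t_{0,j},p_j)$ converges, where $p_j=(\tau_j,t_j)\in M_0$. Choose symmetries $g_j$ such that $p_j'=g_jp_j$ has $0\le\re\tau\le1$, and also $\im\tau\ge y_1$ for a fixed $y_1>0$ if $\chi=0$. If $\chi>0$ we use only translations. By equivariance, $d(\Phi(p_j'),\CS)$ is bounded. By Proposition \ref{prop:escape}, the points $p_j'$ lie in a compact set.

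If $\chi>0$, let $g_j$ be the translation by $k_j$. Then tensoring with $\CO(\kappa k_jx)$ moves a fixed slope stability condition by a bounded distance modulo $\C$. Comparing the masses of $\CO$ and $\CO_x$ shows that $k_j$ is bounded. So $p_j$ lies in a compact set.

If $\chi=0$, the symmetries preserve the locus $t=0$. Hence, modulo $\C$, the point $\Phi(p_j)$ is within a bounded distance of $\Phi(\tau_j,0)$, that is, of $\sigma_{\beta(\tau_j)}$. There are semistable sheaves of every rational slope, so $\beta(\tau_j)=\kappa\tau_j+b$ stays in a compact subset of $\HH$. As $b$ is real, so does $\tau_j$. Proposition \ref{prop:escape} now applies to $p_j$ itself, and shows that it lies in a compact set.

In both cases $t_{0,j}$ is bounded too, since $t_0$ acts through the $\C$-action. So $\Phi:M\to\Stab^\circ(X)$ is a proper local biholomorphism, and hence a finite covering. As $M$ is contractible, it is the universal covering. A nontrivial finite group cannot act freely on a contractible manifold. Therefore $\Phi$ is a biholomorphism. \qed

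\section{Appendix: Airy functions}

In this section we give the local model at a caustic point. The description of $\Stab(A_2)$ by Airy functions is due to Bridgeland, Qiu and Sutherland \cite{BQS}. We need some estimates and a statement on gradings, so we give a direct construction. The properties of $\Ai$ and $\Bi$ used below can be found in \cite[Chapter 9]{DLMF}.

Number the indecomposable objects $F_j$ of $D^b(A_2)$ so that $F_{j+3}=F_j[1]$ and there are triangles $F_{j-1}\to F_j\to F_{j+1}\to F_{j-1}[1]$. For $\xi\in\C$ put
$$\xi_j=e^{-2\pi ij/3}\xi,\qquad A_\xi(F_j)=e^{\pi ij/3}\Ai(\xi_j).$$
This defines a linear form on $K_0(A_2)$. Up to a constant, these numbers are the integrals of $e^{-(x^3/3-\xi x)}dx$ over the Airy contours. For $|\arg\xi_j|\le2\pi/3$ put $w_j=\pi ij/3+\log\Ai(\xi_j)$, using the logarithm which is real on the positive axis. The sectors $V_j=\{|\arg(-\xi_j)|\le\pi/3\}$ cover $\C$, and $w_{j\pm1}$ are defined on $V_j$.

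\begin{lemma}\label{lem:airy}
There is a lift $\Theta:\C\to\Stab(A_2)$ of $\xi\mapsto A_\xi$ such that, on $V_j$, the objects $F_{j\pm1}$ are stable with $w(F_{j\pm1})=w_{j\pm1}$. Moreover:
\begin{enumerate}
\item On $V_j$ we have $\|W\|_{\Theta(\xi)}\le2\max_\pm|W(F_{j\pm1})/A_\xi(F_{j\pm1})|$.
\item The basic functions of each $F_j$ are $O(1+|\xi|^{3/2})$.
\item In the interior of $V_j$, the horizontal thimbles are $F_{j+1}$ and $F_{j-1}$. The gradings defined by $w_{j\pm1}$ fit together to a section of the local system of gradings.
\end{enumerate}
\end{lemma}

\begin{proof}
By the cyclic symmetry it suffices to consider $V_0$. Whenever $\im(w_1-w_{-1})<\pi$, there is a unique stability condition for which $F_{\pm1}$ are stable with $w(F_{\pm1})=w_{\pm1}$. Its hearts are generated by suitable shifts of these two objects.

On the boundary ray $\xi=e^{2\pi i/3}x$, $x\ge0$, we use
$$\Ai(e^{\pm2\pi i/3}x)=\tfrac12e^{\pm\pi i/3}\bigl(\Ai(x)\mp i\Bi(x)\bigr).$$
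The angle $\theta=\arctan(\Bi(x)/\Ai(x))$ increases from $\pi/3$ to $\pi/2$, and
$$\im w_{-1}=\theta-\tfrac{2\pi}3\ <\ \im w_0=\tfrac\pi3-\theta\ <\ \im w_1=\tfrac\pi3 .$$
So $\im(w_1-w_{-1})\le2\pi/3$ on this ray, and by complex conjugation also on the other boundary ray. This harmonic function is bounded above on $V_0$, by the asymptotics of $\Ai$. By the Phragm\'en--Lindel\"of principle it is at most $2\pi/3$ on all of $V_0$. This defines $\Theta$ on $V_0$.

On the ray above, $F_0$ is stable as well, with $w(F_0)=w_0$. So the definitions on $V_0$ and $V_{-1}$ agree there.

The only other object which can be stable on $V_0$, up to shift, is $F_0$. This requires $0<\im(w_1-w_{-1})\le2\pi/3$, and then $|A_\xi(F_0)|\ge\frac12(|A_\xi(F_1)|+|A_\xi(F_{-1})|)$. This gives (1). Statement (2) follows from $\log\Ai(\xi_j)=O(1+|\xi|^{3/2})$.

For (3), the Airy contour is a single horizontal thimble when $|\arg\xi_j|<2\pi/3$. When we cross the ray above, the thimble $F_1$ is unchanged and $F_{-1}$ is replaced by $F_0$. The map $F_{-1}\to F_0$ is an isomorphism modulo $F_1$, and $w_0-w_{-1}\to0$ as $x\to\infty$. This is exactly the rule by which gradings are transported.
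\end{proof}

\end{document}
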